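\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[Elastodynamics without interpenetration]{Existence and non-uniqueness for elastodynamics and Kelvin--Voigt viscoelasticity without interpenetration of matter}
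\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider elastic and Kelvin--Voigt materials whose stored energy blows up as $\det F\to0$, including the compressible neo-Hookean, Mooney--Rivlin and Ogden materials. Every smooth motion with constant total momentum is shown to be a strong limit of weak solutions that are homeomorphisms at each time. In three dimensions it follows that all smooth data have a global weak solution satisfying the local energy inequality, with or without viscosity. Unless the data are steady there are infinitely many such solutions, and they separate instantly. In statics, every smooth deformation is a limit of injective finite-energy weak solutions of the Euler--Lagrange equations with the same boundary values. All these solutions solve the usual referential equations, but in general not their spatial form.
\end{abstract}

\maketitle

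\section{Introduction}

We study the motion of a hyperelastic body, with or without viscosity, described in the reference configuration by
\begin{equation}\label{eq:main}
\partial_{tt}y-\dive S(\nabla y)-\mu\Delta\partial_ty=0,\qquad y|_{t=0}=y_0,\quad \partial_ty|_{t=0}=v_0 .
\end{equation}
Here $S=DW$, $\mu\ge0$ and $y:[0,\infty)\times\R^d\to\R^d$ with $d=2,3$. A matrix $L$ with $\det L>0$ is fixed, and $y-Lx$ is a function on the torus $\T=\R^d/\Z^d$. For $\mu>0$ this is the Kelvin--Voigt model, and for $\mu=0$ it is the system of nonlinear elastodynamics. We write
\[
v=\partial_ty,\qquad F=\nabla y,\qquad \Sigma=S(F)+\mu\nabla v,\qquad \cE=\tfrac12|v|^2+W(F).
\]
Weak solutions are expected to obey the local energy inequality
\begin{equation}\label{eq:entropy}
\partial_t\cE-\dive(\Sigma^Tv)+\mu|\nabla v|^2\le0,
\end{equation}
which for $\mu=0$ is the entropy inequality of the theory of conservation laws \cite{Daf}.

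Matter should neither interpenetrate nor be compressed to zero volume. Hence $y(t,\cdot)$ has to be injective, and realistic stored energies satisfy
\begin{equation}\label{eq:barrier}
W(F)\to\infty\qquad\text{as }\det F\to0^+ .
\end{equation}
Minimizers for such energies have been available since Ball's work \cite{Ball77}. Much less is known in dynamics.

For $\mu>0$, global weak solutions were constructed by Rybka \cite{Ryb} for Lipschitz $S$, and by Friesecke and Dolzmann \cite{FD} for semiconvex $W$ of polynomial growth. Koumatos, Lattanzio, Spirito and Tzavaras \cite{KLST} proved that $H^1$ regularity of $F$ propagates, and obtained uniqueness and regularity in two dimensions. These hypotheses exclude \eqref{eq:barrier}. Its inclusion, together with non-interpenetration, is singled out as an outstanding open problem in \cite[Sec.~2.1]{Tz}. Existence is known when a higher-gradient term is added to the energy \cite{MR,BKS}.

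For $\mu=0$ there are local classical solutions \cite{HKM} and, under a null condition, small global ones on $\R^3$ \cite{Ag,Sid}. For polyconvex energies of polynomial growth there are measure-valued solutions \cite{DST01}, and these coincide with a classical solution as long as it exists \cite{DST12}; see also \cite{KS}. Global existence and uniqueness for dynamic theories of nonlinear elasticity is Problem~12 in Ball's list \cite{Ball02}.

In this work we answer both questions for the weak formulation of \eqref{eq:main}, for all $\mu\ge0$ and for the standard energies satisfying \eqref{eq:barrier}. \emph{Existence holds for all smooth data, and uniqueness fails for all smooth data that are not steady}; see Theorem~\ref{thm:ex}. The solutions are homeomorphisms at every time, their velocity is continuous, $F$ belongs to every $L^p$ with $p<\infty$, and for $d=3$ they satisfy \eqref{eq:entropy}. In particular, the local energy inequality does not select the classical solution, even for a short time.

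These facts follow from an $h$-principle, Theorem~\ref{thm:h}: any smooth motion with constant total momentum can be approximated by exact weak solutions with the same initial data. Its static counterpart, Theorem~\ref{thm:static}, states that any smooth deformation can be approximated by weak equilibria.

The reason is that \eqref{eq:barrier} makes the stress much larger than the energy near $\det F=0$. A thin tube compressed almost to zero length along its axis carries a force of order one at negligible energetic cost. We cut the tube into short segments and collapse each one, except for a small gap that absorbs the elongation. A local rotation points the force in any direction we like. The gaps leave a small error in the stress, which is removed in the same way at the next step. To obtain \eqref{eq:entropy} we also let thin loaded tubes vibrate, so that they transport energy. In three dimensions a line has zero capacity, and the vibration costs almost no viscous dissipation.

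The iteration is a convex integration scheme in the spirit of De Lellis and Sz\'ekelyhidi \cite{DS}. Concentrating a divergence-free field on tubes is the idea of the Mikado flows of \cite{DaS} and of their intermittent versions \cite{MS,BV}. Treating the energy flux as a second error is borrowed from \cite{Is,DK}, and the logarithmic cut-off is that of \cite{CM}. For fluids, existence and non-uniqueness by such methods go back to \cite{DS,Wie,CDK}. In elasticity, the closest results we know are the irregular critical points of specially constructed quasiconvex and polyconvex energies \cite{MSv,Sz}, and the non-uniqueness theorems for non-convex one-dimensional elastodynamics \cite{KK} and for a nonlinear Lam\'e system \cite{MQ}. None of them uses \eqref{eq:barrier}. The new ingredient here is the collapsed tube, which needs no loss of ellipticity and no special design of $W$.

\subsection*{Referential and spatial formulations}
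For smooth solutions, \eqref{eq:main} is equivalent to the balance of momentum in the deformed configuration, obtained by testing with functions of the form $\phi(t,y)$. In statics this spatial form reads
\begin{equation}\label{eq:spatial}
\int S(F)F^T:(\nabla\phi)(y)\,dx=0 .
\end{equation}
Our solutions satisfy the referential equations, which are the ones used in \cite{Daf,FD,KLST}. In general they violate the spatial ones; see Remark~\ref{rem:spatial}. Thus the theorems solve the existence problem in its usual formulation, and also show that this formulation cannot serve as a well-posed theory under \eqref{eq:barrier}. We do not construct global solutions satisfying both forms.

\subsection*{Organization of the paper}
The hypotheses and the results are stated in Section~\ref{sec:results}. Section~\ref{sec:lemmas} introduces subsolutions and the collapsing map. Section~\ref{sec:errors} shows how to remove the errors in the stress and in the energy flux. The dynamic theorems are proved in Section~\ref{sec:dyn}, and the static one in Section~\ref{sec:static}.

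\section{Assumptions on the stored energy and statement of the results}\label{sec:results}

\subsection{Hypotheses}
Let $GL^+$ be the set of $d\times d$ matrices with positive determinant. We assume the following.
\begin{itemize}
\item[(H1)] $W\in C^\infty(GL^+)$ and $W\ge0$.
\item[(H2)] There are a continuous nonincreasing function $P:(0,\infty)\to(0,\infty)$ with $P(0^+)=\infty$, and a continuous function $\omega>0$ on the matrices of rank $d-1$, such that
\[
\frac{W(F)}{P(\det F)}\to0,\qquad \frac{S(F)}{P(\det F)}\to-\omega(F_0)\cof F_0
\]
whenever $F\in GL^+$ tends to a matrix $F_0$ of rank $d-1$.
\end{itemize}
Hypothesis (H2) says that under extreme compression the stress is dominated by a pressure. No convexity is assumed, and no growth condition at infinity.

\begin{lemma}\label{lem:examples}
Let $W(F)=W_0(F)+h(\det F)$, where $W_0$ and $DW_0$ are bounded on bounded subsets of $GL^+$, and $h$ is smooth and convex with $h(0^+)=\infty$. Then (H2) holds.
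\end{lemma}
\begin{proof}
Take $P=\max\{-h',1\}$ and $\omega=1$. We have $S=DW_0+h'(\det F)\cof F$. By convexity, $h(J)\le h(J_0)+J_0P(J)$ for $J<J_0$. Since $J_0$ is arbitrary, $h(J)/P(J)\to0$ as $J\to0$.
\end{proof}

This covers the compressible neo-Hookean, Mooney--Rivlin and Ogden energies. A direct computation gives (H2) also for $|F|^2J^{-2/d}+(J-1)^2$, where $J=\det F$, with $P=J^{-1-2/d}$. The same is true for Hencky's energy $|\log\sqrt{F^TF}|^2$, with $P=|\log J|/J$ for small $J$.

\subsection{Main results}
We write $\|\cdot\|_p$ for the norm of $L^p(\T)$. Data $(y_0,v_0)$ are called \emph{smooth} if $y_0-Lx$ and $v_0$ belong to $C^\infty(\T;\R^d)$ and $y_0$ is an orientation-preserving diffeomorphism of $\R^d$. They are \emph{steady} if $v_0$ is constant and $\dive S(\nabla y_0)=0$.

\begin{definition}\label{def:weak}
A continuous map $y$, with $y-Lx$ periodic, is a weak solution of \eqref{eq:main} if:
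\begin{itemize}
\item $v$ is continuous, $\nabla v\in C([0,\infty);L^2)$, and $F\in C([0,\infty);L^p)$ for all $p<\infty$;
\item for every $t$, $y(t,\cdot)$ is a homeomorphism of $\R^d$ and $\det F(t,\cdot)>0$ a.e.;
\item $W(F)\in C([0,\infty);L^1)$, and $S(F)\in L^1((0,T)\times\T)$ for all $T>0$;
\item $y(0)=y_0$, $v(0)=v_0$, and $\partial_tv=\dive\Sigma$ in the sense of distributions.
\end{itemize}
It is dissipative if $t\mapsto\int\cE\,dx+\mu\int_0^t\|\nabla v\|_2^2\,ds$ is nonincreasing. It is an entropy solution if \eqref{eq:entropy} holds in the sense of distributions.
\end{definition}

\begin{theorem}\label{thm:ex}
Assume (H1)--(H2) and let $\mu\ge0$. For all smooth data, \eqref{eq:main} has a dissipative weak solution on $[0,\infty)$, which is an entropy solution if $d=3$. If the data are not steady, there are infinitely many such solutions. No two of them agree on any interval $[0,\tau]$, $\tau>0$, and none agrees there with a classical solution.
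\end{theorem}

A \emph{smooth motion} is a map $y\in C^\infty([0,\infty)\times\R^d;\R^d)$ such that $y-Lx$ is periodic, each $y(t,\cdot)$ is an orientation-preserving diffeomorphism, and $\int v\,dx$ is constant in time. It need not satisfy any equation. Its \emph{excess dissipation} is
\begin{equation}\label{eq:D}
D(t)=-\frac{d}{dt}\int\cE\,dx-\mu\|\nabla v\|_2^2 .
\end{equation}
Bars, primes and indices on $y$ are inherited by $v,F,\Sigma,\cE,D$. We compare two motions by
\[
d_p(y',y)=\sup_{t\ge0}\Big(\|y'-y\|_\infty+\|F'-F\|_p+\|\nabla v'-\nabla v\|_2+\|W(F')-W(F)\|_1+\big|\{F'\ne F\}\big|\Big).
\]

\begin{theorem}\label{thm:h}
Assume (H1)--(H2) and let $\mu\ge0$. Let $\bar y$ be a smooth motion, let $\eps\in(0,1)$ and $1\le p<\infty$, and let $\gamma$ be a continuous function on $[0,\infty)$ that is positive a.e. Then there is a weak solution $y$ with the same initial data as $\bar y$ such that
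\[
d_p(y,\bar y)+\sup|v-\bar v|\le\eps .
\]
It satisfies \eqref{eq:D} with a continuous function $D$ such that $|D-\bar D|\le\gamma$. If $d=3$, then moreover
\begin{equation}\label{eq:local}
\partial_t\cE-\dive(\Sigma^Tv)+\mu|\nabla v|^2=-D(t)
\end{equation}
in the sense of distributions.
\end{theorem}

The last result concerns the displacement problem of elastostatics.

\begin{theorem}\label{thm:static}
Assume (H1)--(H2). Let $\Omega\subset\R^d$ be open and bounded, and let $\bar y$ be a smooth orientation-preserving diffeomorphism defined near $\overline\Omega$. For all $\eps>0$ and $1\le p<\infty$ there is a homeomorphism $y:\overline\Omega\to\bar y(\overline\Omega)$ with the following properties. It equals $\bar y$ on $\partial\Omega$, belongs to $W^{1,r}(\Omega)$ for all $r<\infty$, and satisfies
\[
\det\nabla y>0\ \text{ a.e.},\qquad S(\nabla y)\in L^1(\Omega),\qquad \dive S(\nabla y)=0\ \text{ in }\mathcal D'(\Omega),
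\]
as well as
\[
\|y-\bar y\|_{L^\infty}+\|\nabla y-\nabla\bar y\|_{L^p}+\|W(\nabla y)-W(\nabla\bar y)\|_{L^1}+\big|\{\nabla y\ne\nabla\bar y\}\big|\le\eps .
\]
\end{theorem}

In particular, a neo-Hookean ball with affine boundary values has infinitely many injective weak equilibria of finite energy. This should be compared with the uniqueness theorem of Knops and Stuart for smooth equilibria \cite{KnS}. Theorem~\ref{thm:static} makes no assertion about minimizers.

\begin{remark}\label{rem:spatial}
Suppose that $|S(F)F^T|\le C(1+W(F))$, a condition from \cite{Ball02} that the usual energies satisfy. In Theorem~\ref{thm:static}, $S(\nabla y)\nabla y^T$ then converges in $L^1$ to $S(\nabla\bar y)\nabla\bar y^T$ as $\eps\to0$. If $\bar y$ is not an equilibrium, \eqref{eq:spatial} therefore fails for small $\eps$. A Lipschitz weak solution does satisfy \eqref{eq:spatial}, because Lipschitz test functions are allowed when the stress is integrable. So the regularity $W^{1,r}$, $r<\infty$, cannot be improved to $W^{1,\infty}$.
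\end{remark}

\section{Some auxiliary lemmas}\label{sec:lemmas}

\subsection{The stress near singular matrices}

\begin{lemma}\label{lem:K}
Let $\cK$ be a compact set of matrices with $\det\ge0$ and rank at least $d-1$. There is $C$, and for every $\beta>0$ there is $C_\beta$, such that for $F\in\cK\cap GL^+$ and $|G|\le1$,
\[
W(F)\le C_\beta+\beta P(\det F),\qquad |S(F):G|\le C_\beta+P(\det F)\big(C|\cof F:G|+\beta\big).
\]
\end{lemma}
\begin{proof}
Let $C$ bound $\omega$ on the singular matrices of $\cK$. By (H2), each of these matrices has a neighbourhood in which both inequalities hold with $C_\beta=0$. The rest of $\cK$ is a compact subset of $GL^+$.
\end{proof}

\subsection{Inverting the divergence}
For a finite measure $f$ on $\T$ with zero total mass, set $\cG f=\nabla\Delta^{-1}f$. For vector-valued $f$ this is applied to each component. Then $\dive\cG f=f$. The operator $\cG$ is the convolution with an integrable kernel, so $\|\cG f\|_1\le C|f|(\T)$. Approximating the kernel in $L^1$ by continuous functions shows that
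\begin{equation}\label{eq:compact}
\|\cG f_n\|_1\to0\quad\text{if the measures $f_n$ are bounded and converge weakly to }0 .
\end{equation}

A sequence of functions $\xi_n(t,x)$ will be called \emph{$j$-negligible} if it has the following three properties. The $\xi_n$ vanish outside a fixed bounded time interval. Both $\xi_n(t)$ and $\partial_j\xi_n(t)$ are measures on $\T$, bounded uniformly in $n$ and $t$. Finally, $\xi_n(t)\rightharpoonup0$ for every $t$.

Multiplication by a smooth function preserves these properties. By \eqref{eq:compact} and dominated convergence, they imply
\begin{equation}\label{eq:negl}
\cG\partial_j\xi_n\to0\quad\text{in }L^1((0,\infty)\times\T).
\end{equation}

\subsection{Subsolutions}
Fix $\gamma$ as in Theorem~\ref{thm:h}. The set $\cI=\{t>0:\gamma(t)>0\}$ is open and has full measure. Fix also a continuous weight $\varpi:[0,\infty)\to(0,1]$, to be chosen in Section~\ref{sec:dyn}, and put
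\[
\|f\|_*=\int_0^\infty\varpi(t)\|f(t)\|_1\,dt .
\]

\begin{definition}
A subsolution is a triple $(y,R,q)$, where $y$ is a smooth motion, $R$ is a matrix field and $q$ is a vector field with $\|R\|_*+\|q\|_*<\infty$, such that $K=\Sigma+R$ satisfies, for a.e.\ $t$,
\begin{equation}\label{eq:sub}
\partial_tv=\dive K,\qquad \partial_t\cE+\mu|\nabla v|^2+D=\dive(K^Tv+q)\qquad\text{in }\mathcal D'(\T).
\end{equation}
\end{definition}

A smooth motion $y'$ is \emph{$(\eps,p)$-close} to $y$ if $y'=y$ for $t$ outside a compact subset of $\cI$, $d_p(y',y)\le\eps$, and $|D'-D|\le\eps\gamma$.

A sequence $y_n$ of smooth motions is a \emph{small perturbation} of $y$ if:
\begin{itemize}
\item[(P1)] $y_n=y$ for $t$ outside a fixed compact subset of $\cI$, and $v_n-v$ is uniformly bounded;
\item[(P2)] $d_p(y_n,y)\to0$ for every $p<\infty$;
\item[(P3)] $\sup_t\big(\|\partial_t(v_n-v)\|_1+\|\partial_t(W(F_n)-W(F))\|_1\big)\to0$.
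\end{itemize}

The next lemma computes the errors produced by a small perturbation. In it, $o(1)$ refers to $\|\cdot\|_*$.

\begin{lemma}\label{lem:update}
Let $(y,R,q)$ be a subsolution and let $y_n$ be a small perturbation of $y$. Let $\xi_n$ (vector-valued) and $\nu_n$ (scalar) be $j$-negligible, let $g$ be smooth with compact support, and suppose that
\begin{equation}\label{eq:corr}
X_n:=\xi_n\cdot(v_n-v)-g-\nu_n=o(1).
\end{equation}
Then there are subsolutions $(y_n,R_n,q_n)$ with
\[
R_n=R+\xi_n\otimes e_j-\big(S(F_n)-S(F)\big)+o(1),\qquad q_n=q-ge_j+o(1).
\]
Moreover, for all $\eps$ and $p$, $y_n$ is $(\eps,p)$-close to $y$ when $n$ is large.
\end{lemma}
\begin{proof}
The function $v_n-v$ has zero mean. By (P2) and Poincar\'e's inequality it tends to $0$ in $H^1$, uniformly in $t$. Together with (P1) and (P3), this shows that
\[
\partial_t(\cE_n-\cE)+\mu\big(|\nabla v_n|^2-|\nabla v|^2\big)\to0\quad\text{in }L^1(\T),\ \text{uniformly in }t .
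\]
The integral of this function is $D-D_n$. Since $\gamma$ is bounded below on compact subsets of $\cI$, the last assertion follows. Let $f_n$ be the displayed function plus $D_n-D$. It has zero mean and tends to $0$ in the same sense.

Set
\[
H_n=\cG\big(\partial_t(v_n-v)-\partial_j\xi_n\big),\qquad K_n=K+\xi_n\otimes e_j+H_n,\qquad R_n=K_n-\Sigma_n .
\]
Then $\dive K_n=\partial_tv_n$, and $H_n=o(1)$ by (P3) and \eqref{eq:negl}. As $\nabla v_n-\nabla v=o(1)$, we obtain the formula for $R_n$. Next set
\[
q_n=q-ge_j-K^T(v_n-v)-H_n^Tv_n-X_ne_j+\cG\big(f_n-\partial_j(\xi_n\cdot v+\nu_n)\big).
\]
Expanding $K_n^Tv_n$, we find
\[
K_n^Tv_n+q_n=K^Tv+q+(\xi_n\cdot v+\nu_n)e_j+\cG\big(f_n-\partial_j(\xi_n\cdot v+\nu_n)\big).
\]
The divergence of the right-hand side is $\dive(K^Tv+q)+f_n$, which is the second equation in \eqref{eq:sub} for $y_n$. Finally, $K^T(v_n-v)=o(1)$ by dominated convergence. The last three terms in $q_n$ are $o(1)$ by the estimates above, \eqref{eq:corr} and \eqref{eq:negl}.
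\end{proof}

\subsection{The collapsing map}
Write $z=(z_1,z')$. Let $U=[-2,2]\times[-\frac12,\frac12]^{d-1}$ and $U_\delta=(1-\delta)U$.

\begin{lemma}\label{lem:block}
Let $\delta\in(0,1)$ and $O\in SO(d)$. There are maps $\Phi_{a,s}:\R^d\to\R^d$, jointly smooth in $(a,s,z)\in[0,1]^2\times\R^d$, and a smooth function $\ell\ge0$ that vanishes exactly on $U_\delta$, such that:
\begin{enumerate}
\item $\Phi_{a,s}$ is the identity outside a fixed compact subset of $(-2,2)^d$, it is a diffeomorphism if $a>0$, and $\Phi_{1,0}$ is the identity;
\item $\det\nabla\Phi_{a,s}=a+(1-a)\ell$, and $\nabla\Phi_{a,s}$ has rank at least $d-1$;
\item $\nabla\Phi_{a,1}=O\diag(a,1,\dots,1)$ on $U_\delta$ if $a\le\frac14$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\chi_1\in C_c^\infty(-2,2)$ with $\chi_1(z_1)=-z_1$ for $|z_1|\le2(1-\delta)$ and $\chi_1'>-1$ elsewhere. Choose $\chi_2\in C_c^\infty((-\frac12,\frac12)^{d-1})$ equal to $1$ on the cross-section of $U_\delta$, with $0\le\chi_2<1$ elsewhere. Put
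\[
\ell=1+\chi_1'\chi_2,\qquad \Gamma_a(z)=z+(1-a)\chi_1(z_1)\chi_2(z')e_1 .
\]
The map $\Gamma_a$ fixes $z'$, and the $z_1$-derivative of its first component is $a+(1-a)\ell$. So it is a diffeomorphism for $a>0$, and its gradient always has rank at least $d-1$. On $U_\delta$ we have $\Gamma_a(z)=(az_1,z')$, which lies in the open unit ball if $a\le\frac14$.

Write $O=\exp A$ with $A$ skew. Let $\zeta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. The map $\Psi_s(z)=\exp(s\zeta(|z|)A)z$ rotates each sphere centred at the origin. It is therefore a volume-preserving diffeomorphism, and $\Psi_1(z)=Oz$ on the unit ball. Take $\Phi_{a,s}=\Psi_s\circ\Gamma_a$.
\end{proof}

\section{Removing the errors}\label{sec:errors}

\subsection{The error in the stress}
The following proposition removes one column of $R$. It is the only place where (H2) is used.

\begin{proposition}\label{prop:stress}
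Let $(y,R,q)$ be a subsolution, and let $j\in\{1,\dots,d\}$, $\eps>0$ and $p<\infty$. There is a subsolution $(y',R',q')$ such that $y'$ is $(\eps,p)$-close to $y$, $\sup|v'-v|\le\eps$, and
\[
\|S(F')-S(F)\|_*\le\|Re_j\|_*+\eps,\qquad \|R'-(R-Re_j\otimes e_j)\|_*+\|q'-q\|_*\le\eps .
\]
\end{proposition}
\begin{proof}
We take $j=1$, since the other cases differ only in notation. Fix $\delta\in(0,1)$. We construct a small perturbation $y_n$ of $y$. Constants $C$ may depend on $\delta$ and on the subsolution, but not on $n$.

\smallskip
\noindent\emph{Step 1: The target force.}
For $O\in SO(d)$, the matrix $F^O=F\,O\diag(0,1,\dots,1)$ has rank $d-1$, and
\[
-\omega(F^O)\cof F^O=\sigma_O\otimes e_1,\qquad \sigma_O:=-\omega(F^O)\,(\cof F)\,Oe_1 .
\]
The vector $\sigma_O(t,x)$ is continuous in $(O,t,x)$ and never zero. For fixed $(t,x)$ it takes every direction as $O$ varies.

Choose a step function $r=\sum_Br_B\mathbf 1_B$ with $\|Re_1-r\|_*\le\delta$. The sum is finite and $r_B\neq0$. The boxes $B=I_B\times Q_B$ have disjoint interiors, each $I_B\subset\cI$ is a compact interval, and each $Q_B$ is a cube with edges parallel to the axes. After subdividing the boxes, uniform continuity provides $O_B\in SO(d)$ and $\kappa_B>0$ such that
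\begin{equation}\label{eq:direction}
|\kappa_B\sigma_{O_B}-r_B|\le\delta|r_B|\quad\text{on }B .
\end{equation}
Let $\Phi^B_{a,s}$ be given by Lemma~\ref{lem:block} for $\delta$ and $O_B$. Choose $s_B\in C_c^\infty(\operatorname{int}I_B;[0,1])$ such that $I_B'=\{s_B=1\}$ satisfies $\int_{I_B\setminus I'_B}\varpi\le\delta\int_{I_B}\varpi$.

\smallskip
\noindent\emph{Step 2: Concentration on tubes.}
Set $P_n=P(1/n)$ and $\theta_B=\kappa_B/P_n$. We take $n$ so large that $\theta_B<4^{1-d}$, and that $J:=\det F\ge4/n$ on all the boxes. Let $N=N(n)\ge n$ be an integer, to be fixed in Step~3.

Divide $Q_B$ into $N^{d-1}$ equal columns parallel to $e_1$. In each column take the coaxial tube of square cross-section that fills the fraction $\theta_B$ of the column. Let $\rho_B\le C/N$ be the width of these tubes and $T_B$ their union. Define
\[
Z_n=\sum_B\theta_B^{-1}r_B\mathbf 1_{I_B\times T_B},\qquad \xi_n=Z_n-r .
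\]
Then $\|Z_n\|_*=\|r\|_*$.

The contribution of a box $B$ to $\xi_n$ is independent of $x_1$ inside $Q_B$, and has zero mean on each cross-section of each column. Its $x_1$-derivative is a measure on two faces of $Q_B$, with mass bounded independently of $n$. Since $N\to\infty$, the sequence $\xi_n$ is $1$-negligible.

\smallskip
\noindent\emph{Step 3: The new motion.}
Along the axis of each tube, place as many adjacent cubes $x_c+\rho_B[-2,2]^d$ as fit in its column. The segments $x_c+\rho_BU$ fill the tube, except for a piece of length less than $4\rho_B$. For $t\in I_B$ and $x=x_c+\rho_Bz$ in such a cube, put
\[
a=1-s_B(t)+\frac{s_B(t)}{nJ(t,x_c)},\qquad X=x_c+\rho_B\Phi^B_{a,s_B(t)}(z),\qquad \tilde y(t,x)=y(t,X).
\]
Note that $1/(nJ(t,x_c))\le a\le1$. Denote by $\cN$ the set of these points $(t,x)$, and put $\tilde y=y$ outside $\cN$.

By Lemma~\ref{lem:block}(1), $\tilde y$ is smooth, and $\tilde y(t,\cdot)$ is the composition of $y(t,\cdot)$ with an orientation-preserving diffeomorphism. Hence
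\[
y_n=\tilde y-\int_{\T}(\tilde y-y)\,dx
\]
is a smooth motion. Its gradient equals $F$ outside $\cN$, and $F(t,X)\nabla\Phi^B_{a,s_B}(z)$ in $\cN$. The time derivatives of $a$ are bounded independently of $n$. So on bounded time intervals the slices $\cN_t$ and the new motion satisfy
\begin{equation}\label{eq:basic}
|\cN_t|\le\frac C{P_n},\qquad |\partial_t^k(y_n-y)|\le\frac CN,\qquad |\partial_t^kF_n|\le C\qquad(k=0,1,2).
\end{equation}

By Lemma~\ref{lem:block}(2), the values of $F_n$ on $\cN$ lie in a set $\cK$ as in Lemma~\ref{lem:K}, independent of $n$. Moreover, on $\cN$,
\begin{equation}\label{eq:Jn}
J_n:=\det F_n=J(t,X)\big(a+(1-a)\ell(z)\big)\ge\frac1n\,\frac{J(t,X)}{J(t,x_c)} .
\end{equation}
Equality holds on the union $\cC$ of the \emph{cores} $I_B'\times(x_c+\rho_BU_\delta)$. The last quotient is $1+O(1/N)$. As $P$ is continuous and nonincreasing, we can fix $N(n)$ so large that
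\begin{equation}\label{eq:pressure}
P(J_n)\le2P_n\ \text{ on }\cN,\qquad |P(J_n)-P_n|\le P_n/n\ \text{ on }\cC .
\end{equation}

\smallskip
\noindent\emph{Step 4: The perturbation is small.}
Let $\beta>0$ be small. By Lemma~\ref{lem:K} and \eqref{eq:pressure}, $W(F_n)\le C_\beta+2\beta P_n$ on $\cN$.

We need a similar bound for the time derivative. The function $J_n$ is positive and $|\partial_t^2J_n|\le C$. Taylor's formula at the times $t\pm\beta$ therefore gives $|\partial_tJ_n|\le J_n/\beta+C\beta$ on $\cN$. At points where $J_n\le\beta^2$ we thus have
\[
|\cof F_n:\partial_tF_n|=|\partial_tJ_n|\le C\beta .
\]
At the other points $F_n$ lies in a compact subset of $GL^+$ that does not depend on $n$. In both cases Lemma~\ref{lem:K} yields
\[
|\partial_tW(F_n)|=|S(F_n):\partial_tF_n|\le C_\beta+C\beta P_n\quad\text{on }\cN .
\]
Integrate both bounds over $\cN_t$, using \eqref{eq:basic}, and let first $n\to\infty$ and then $\beta\to0$. We obtain
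\[
\sup_t\Big(\|W(F_n)-W(F)\|_1+\|\partial_t(W(F_n)-W(F))\|_1\Big)\to0 .
\]
The remaining parts of (P1)--(P3) follow directly from \eqref{eq:basic}, since $\nabla v_n=\partial_tF_n$.

\smallskip
\noindent\emph{Step 5: The new stress.}
We claim that
\begin{equation}\label{eq:claim}
\limsup_{n\to\infty}\|S(F_n)-S(F)-Z_n\otimes e_1\|_*\le(d+2)\,\delta\,\|r\|_* .
\end{equation}
The integrand vanishes outside $\cN$, except on the leftover pieces of the tubes. These pieces contribute $o(1)$, and so does the integral of $|S(F)|$ over $\cN$.

On the cores, $a=1/(nJ(t,x_c))\le\frac14$. By Lemma~\ref{lem:block}(3), $F_n-F^{O_B}\to0$ uniformly there. By (H2) and \eqref{eq:pressure},
\[
S(F_n)=P_n\big(\sigma_{O_B}\otimes e_1+o(1)\big)\quad\text{uniformly on the cores in }B .
\]
There $Z_n=P_nr_B/\kappa_B$. In view of \eqref{eq:direction} and \eqref{eq:basic}, the cores contribute at most $\delta\|r\|_*+o(1)$ to \eqref{eq:claim}.

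On $\cN\setminus\cC$ the quantity $b=\max\{1-s_B(t),\ell(z)\}$ is positive, and \eqref{eq:Jn} gives $J_n\ge\min\{1,b\}/C$. Hence $|S(F_n)|\le C_\beta$ where $b\ge\beta$. The set where $0<b<\beta$ fills a fraction of $\cN$ that tends to $0$ with $\beta$, uniformly in $n$. On this set $|S(F_n)|\le CP_n$, by Lemma~\ref{lem:K} and \eqref{eq:pressure}. Since $|\cN|\le C/P_n$, the integral of $|S(F_n)|$ over $\cN\setminus\cC$ tends to $0$.

Finally, the part of $\|Z_n\|_*$ carried by $\cN\setminus\cC$ is at most $(d+1)\delta\|r\|_*$. This follows from the choice of $I_B'$ and from $|U\setminus U_\delta|\le d\delta|U|$. Thus \eqref{eq:claim} holds.

\smallskip
\noindent\emph{Step 6: Conclusion.}
Since $v_n\to v$ uniformly, Lemma~\ref{lem:update} applies with $g=\nu_n=0$. It gives subsolutions with $q_n=q+o(1)$ and
\[
R_n=R-r\otimes e_1+\big(Z_n\otimes e_1-S(F_n)+S(F)\big)+o(1).
\]
Recall that $\|Re_1-r\|_*\le\delta$ and $\|Z_n\|_*=\|r\|_*\le\|Re_1\|_*+\delta$. By \eqref{eq:claim}, it suffices to take $\delta$ small and then $n$ large.
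\end{proof}

\subsection{The error in the energy flux}
We now remove one component of $q$, at the price of enlarging $R$.

\begin{proposition}\label{prop:flux}
Let $d=3$, let $(y,R,q)$ be a subsolution, and let $j\in\{1,2,3\}$, $\alpha,\eps>0$ and $p<\infty$. There is a subsolution $(y',R',q')$ such that $y'$ is $(\eps,p)$-close to $y$, $\sup|v'-v|\le2\alpha$, and
\[
\|R'-R\|_*\le\frac2\alpha\|q\cdot e_j\|_*+\eps,\qquad \|S(F')-S(F)\|_*+\|q'-(q-(q\cdot e_j)e_j)\|_*\le\eps .
\]
\end{proposition}
\begin{proof}
Again let $j=1$, and write $x=(x_1,x')$. Choose $g\in C_c^\infty(\cI\times\mathbb T^3)$ with $\|g-q\cdot e_1\|_*\le\delta$. Choose $\psi\in C_c^\infty(\cI;[0,1])$ with $\psi g=g$. Set
\[
\rho=e^{-n^3},\qquad \lambda=\rho^{-5/4},\qquad \varrho(x')=\operatorname{dist}(x',n^{-1}\Z^2).
\]
Let $m_n(x')$ be the multiple of the indicator function of $\{\varrho<\rho\}$ that has mean $1$. Let $\varphi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac34]$ and to $1$ on $[1,\infty)$. Let $w_n(x')$ be $\varphi(\log\varrho/\log\rho)$ minus its mean.

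For large $n$ the function $w_n$ is smooth, $|w_n|\le1$, and $w_n=1-o(1)$ on the support of $m_n$. Its gradient is supported in $\{\rho\le\varrho\le\rho^{3/4}\}$ and is bounded by $C/(\varrho|\log\rho|)$. Therefore
\begin{equation}\label{eq:w}
\|w_n\|_1\le Cn^2\rho^{3/2},\qquad \|\nabla w_n\|_\infty\le\frac C\rho,\qquad \|\nabla w_n\|_2^2\le\frac{Cn^2}{|\log\rho|}=\frac Cn .
\end{equation}

With $k(\tau)=(\cos\tau,\sin\tau,0)$, define
\[
y_n=y+\frac\alpha\lambda\,\psi\,w_n\,k(\lambda t),\qquad \xi_n=\frac g\alpha\,(m_n-1)\,k'(\lambda t),\qquad \nu_n=g\,(m_n-1).
\]
By \eqref{eq:w}, $\sup|F_n-F|\le C\rho^{1/4}$. So $y_n$ is a smooth motion for large $n$, and $W(F_n)-W(F)$ and $S(F_n)-S(F)$ tend to $0$ uniformly. Also, uniformly in $t$,
\[
v_n-v=\alpha\psi w_nk'(\lambda t)+O(1/\lambda),\qquad \|\nabla v_n-\nabla v\|_2\le\frac C{\sqrt n},\qquad \|\partial_t(v_n-v)\|_1\le Cn^2\rho^{1/4}.
\]
Since $\partial_tW(F_n)=S(F_n):\nabla v_n$ and $|\{F_n\ne F\}|\le Cn^2\rho^{3/2}$, the sequence $y_n$ is a small perturbation of $y$.

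The function $m_n-1$ is independent of $x_1$, is bounded in $L^1$, and tends weakly to $0$. Hence $\xi_n$ and $\nu_n$ are $1$-negligible. As $|k'|=1$,
\[
\xi_n\cdot(v_n-v)=g(m_n-1)w_n+o(1)=gm_n+o(1)=g+\nu_n+o(1),
\]
which is \eqref{eq:corr}. Lemma~\ref{lem:update} gives subsolutions with $R_n=R+\xi_n\otimes e_1+o(1)$ and $q_n=q-ge_1+o(1)$. Finally, $\limsup\|\xi_n\|_*\le2\|g\|_*/\alpha$. Take $\delta$ small and then $n$ large.
\end{proof}

\section{Global existence and non-uniqueness}\label{sec:dyn}

\subsection{Proof of Theorem~\ref{thm:h}}
We give the proof for $d=3$. For $d=2$ one skips Proposition~\ref{prop:flux} and all the statements about $q$.

\smallskip
\noindent\emph{Step 1: The first subsolution.}
The functions $\partial_t\bar v$ and $\partial_t\bar\cE+\mu|\nabla\bar v|^2+\bar D$ have zero mean. So \eqref{eq:sub} holds for $y^0=\bar y$ with
\[
K^0=\cG\partial_t\bar v,\qquad R^0=K^0-\bar\Sigma,\qquad q^0=\cG\big(\partial_t\bar\cE+\mu|\nabla\bar v|^2+\bar D\big)-(K^0)^T\bar v .
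\]
These fields are continuous. We choose the weight $\varpi$ so that $\|R^0\|_*+\|q^0\|_*<\infty$.

\smallskip
\noindent\emph{Step 2: The iteration.}
Suppose that $(y^k,R^k,q^k)$ has been constructed. Put $\alpha_k=2^{-k}\eps/28$. For $1\le l\le k$ let
\[
c_l=\inf\big\{|y^l(t,x)-y^l(t,x')|:\ t\le l,\ |x-x'|\ge1/l\big\}.
\]
This number is positive, because $y^l(t,\cdot)$ is injective and $y^l-Lx$ is periodic. Choose $\eps_k>0$ with
\begin{equation}\label{eq:epsk}
\eps_k\le4^{-k-1}\eps,\qquad \eps_k\le2^{-k-3}c_l\quad(1\le l\le k).
\end{equation}
Apply Proposition~\ref{prop:flux} with $\alpha=\alpha_k$ for $j=1,2,3$, and then Proposition~\ref{prop:stress} for $j=1,2,3$, each time with a sufficiently small tolerance. The result is a subsolution $(y^{k+1},R^{k+1},q^{k+1})$ such that $y^{k+1}$ is $(\eps_k,p+k)$-close to $y^k$ and
\begin{gather*}
\sup|v^{k+1}-v^k|\le7\alpha_k,\qquad \|R^{k+1}\|_*+\|q^{k+1}\|_*\le\eps_k,\\
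\|S(F^{k+1})-S(F^k)\|_*\le C\big(\|R^k\|_*+\|q^k\|_*/\alpha_k\big)+\eps_k .
\end{gather*}
Here $C$ is an absolute constant. For $k\ge1$ the last right-hand side is at most $C'2^{-k}$.

\smallskip
\noindent\emph{Step 3: The limit.}
All the increments are summable. Hence $y^k\to y$ and $v^k\to v$ uniformly. Uniformly in $t$, $F^k\to F$ in $L^r$ for every $r<\infty$, $\nabla v^k\to\nabla v$ in $L^2$, and $W(F^k)$ converges in $L^1$. The stresses $S(F^k)$ converge in the norm $\|\cdot\|_*$. The functions $D^k$ converge locally uniformly to some $D$ with $|D-\bar D|\le\gamma$.

For each $t$ we have $\sum_k|\{F^{k+1}\neq F^k\}|<\infty$. So for a.e.\ $x$, $F^k(t,x)=F(t,x)$ for all large $k$. It follows that $\det F>0$ a.e., and that the limits of $W(F^k)$ and $S(F^k)$ are $W(F)$ and $S(F)$. Summing the increments gives $d_p(y,\bar y)+\sup|v-\bar v|\le\eps$.

By \eqref{eq:epsk}, $\sup|y-y^l|\le c_l/4$. Thus $|y(t,x)-y(t,x')|\ge c_l/2$ whenever $t\le l$ and $|x-x'|\ge1/l$. As $l$ is arbitrary, $y(t,\cdot)$ is injective. It is also continuous and proper, so it is a homeomorphism of $\R^d$ by invariance of domain.

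Each $y^k$ has the initial data of $\bar y$. In $L^1_{\rm loc}$ we have $R^k\to0$ and $q^k\to0$, and hence $K^k\to\Sigma$ and $(K^k)^Tv^k\to\Sigma^Tv$. Passing to the limit in \eqref{eq:sub} gives $\partial_tv=\dive\Sigma$ and \eqref{eq:local}. Passing to the limit in the time integral of \eqref{eq:D} gives the total energy balance. \qed

\subsection{Proof of Theorem~\ref{thm:ex}}
If the data are steady, then $y_0+tv_0$ is a classical solution. Assume that they are not. We construct smooth motions whose excess dissipation is positive a.e.

Write $v_0=V+c\phi$, where $V$ is constant, $c\ge0$, and $\phi$ is smooth and periodic with zero mean and $\|\phi\|_2=1$. Choose $u_0>0$ so that $y_0+u\phi$ is an orientation-preserving diffeomorphism for $|u|\le u_0$. For such $u$ put
\[
E(u)=\int W(\nabla y_0+u\nabla\phi)\,dx\ge0 .
\]
If $c=0$, then $\dive S(\nabla y_0)\ne0$ and $\phi$ is at our disposal. In that case we choose $\phi$ so that $E'(0)\ne0$.

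For $\Lambda>0$, solve
\[
\ddot u+E'(u)+\big(\mu\|\nabla\phi\|_2^2+\Lambda e^t\big)\dot u=0,\qquad u(0)=0,\quad\dot u(0)=c .
\]
Multiplying by $\dot u$ gives
\[
\tfrac12\dot u(t)^2+\Lambda\int_0^te^s\dot u^2\,ds\le E_*:=\tfrac12c^2+E(0).
\]
By the Cauchy--Schwarz inequality, $|u|\le(E_*/\Lambda)^{1/2}$. So for $\Lambda\ge\Lambda_0:=1+4E_*/u_0^2$ the solution is global, and
\[
\bar y=y_0+tV+u(t)\phi
\]
is a smooth motion with data $(y_0,v_0)$. Its excess dissipation is $\bar D=\Lambda e^t\dot u^2$.

If $\dot u$ and $\ddot u$ vanished at the same time, then $u$ would be constant, by uniqueness for the differential equation. This is impossible, since $c\ne0$ or $E'(0)\ne0$. Hence the zeros of $\bar D$ are isolated.

Apply Theorem~\ref{thm:h} with $\gamma=\bar D/2$. We obtain a weak solution with
\[
\tfrac12\bar D\le D\le\tfrac32\bar D .
\]
It is dissipative, and by \eqref{eq:local} it is an entropy solution if $d=3$. A classical solution has $D=0$, so it differs from ours on every interval $[0,\tau]$.

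As $t\to0$, $\bar D(t)\sim\Lambda c^2$ if $c>0$, and $\bar D(t)\sim\Lambda E'(0)^2t^2$ if $c=0$. The solutions obtained for $\Lambda=4^i\Lambda_0$, $i\in\mathbb N$, therefore have pairwise different functions $D$ on every interval $[0,\tau]$. Since $D$ is determined by the solution through \eqref{eq:D}, the proof is complete. \qed

\section{Equilibria}\label{sec:static}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Call $(y,R)$ a subsolution if $y$ is the composition of $\bar y$ with a smooth diffeomorphism of $\Omega$ that is the identity outside a compact subset, $R\in L^1(\Omega)$, and
\[
\dive\big(S(\nabla y)+R\big)=0\quad\text{in }\mathcal D'(\Omega).
\]
The pair $(\bar y,-S(\nabla\bar y))$ is a subsolution.

Given a subsolution and an index $j$, carry out the construction of Proposition~\ref{prop:stress} without the time variable. The boxes are now closed cubes in $\Omega$, $s_B=1$, and $y_n=\tilde y$, with no translation subtracted. Steps~1--5 show that $y_n\to y$ uniformly and in $W^{1,r}$ for all $r<\infty$, that $W(F_n)\to W(F)$ in $L^1$, and that $|\{F_n\ne F\}|\to0$. They also give \eqref{eq:claim} in the norm of $L^1(\Omega)$.

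Regard $\Omega$ as a subset of a large torus, extend $\xi_n$ by zero, and set
\[
R_n=R+\xi_n\otimes e_j-\big(S(F_n)-S(F)\big)-\cG\partial_j\xi_n .
\]
Then $(y_n,R_n)$ is a subsolution, and the last term tends to $0$ in $L^1$ by \eqref{eq:compact}. Do this successively for $j=1,\dots,d$. The error $R$ becomes as small as we wish, while the stress changes by at most $d\|R\|_{L^1}$ plus an arbitrarily small amount.

Now iterate with tolerances as in \eqref{eq:epsk}, where $c_l$ is defined with $x,x'\in\overline\Omega$. As in Section~\ref{sec:dyn}, the maps $y^k$ converge to an injective map $y$ that satisfies the stated estimates, and $S(\nabla y^k)\to S(\nabla y)$ in $L^1$. Since $R^k\to0$ in $L^1$, we obtain $\dive S(\nabla y)=0$. Each $y^k$ equals $\bar y$ on $\partial\Omega$ and maps $\overline\Omega$ onto $\bar y(\overline\Omega)$. Both properties pass to the uniform limit, so $y$ is a homeomorphism between these compact sets.
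\end{proof}

\end{document}
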